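# Extended weak order is a lattice for every Coxeter group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Dyer's conjecture that the biclosed sets of positive roots of any Coxeter group form a complete ortholattice, in which the join is the closure of the union. We show that this lattice is profinite, algebraic and completely semidistributive, that every maximal chain comes from a reflection order, and that every braid graph of reflection orders is connected. The lattice property was previously known for finite groups, affine groups and groups of rank at most three.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with positive roots $\Phi^+$. A set $A\subseteq\Phi^+$ is *closed* if it contains every root that is a nonnegative combination of two of its elements. It is *biclosed* if both $A$ and $\Phi^+\setminus A$ are closed. The *extended weak order* $\mathcal B$ is the set of biclosed sets, ordered by inclusion.

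A *line* is the intersection of $\Phi^+$ with a plane spanned by two roots. Its two extreme roots are its *endpoints*, and its other roots are *interior*. A *reflection order* is a total order on $\Phi^+$ that is monotone along every line. The *braid graph* of a finite set $R\subseteq\Phi^+$ has as vertices the restrictions of reflection orders to $R$. Two vertices are adjacent if they differ by reversing a consecutive block of the form $R\cap L$, with $L$ a line.

### Previous results

Dyer conjectured that $\mathcal B$ is a complete lattice whose joins are closures of unions, and that every maximal chain of $\mathcal B$ comes from a reflection order [D3]. He also conjectured that all braid graphs are connected (see [Wa, §6]). For finite $W$ these statements are known. For infinite $W$ the best previous results are the following.

* Wang [Wa] proved, for the affine Weyl groups of rank three, that $\mathcal B$ is a complete algebraic ortholattice and that the braid graphs are connected. I know of no later progress on braid graphs.
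* Barkley and Speyer [BS] proved the lattice property, the closure formula and the statement on maximal chains for all affine groups. Dyer had obtained the last of these in unpublished work.
* Barkley, Defant, Hersh, McCammond, McConville and Speyer [B+] proved the lattice property and the statement on maximal chains for all groups of rank three.
* Barkley [Ba] proved that $\mathcal B$ is a profinite semidistributive lattice for the affine and infinite symmetric groups, and conjectured this for all $W$.

The recent counterexample in [GPX] concerns a different conjectural formula for joins, based on Bruhat paths.

### The new result

**Theorem.** *Let $(W,S)$ be any Coxeter system.*

**(A)** *$\mathcal B$ is a complete ortholattice, and $\bigvee A_i$ is the closure of $\bigcup A_i$. More precisely, a root lies in $\bigvee A_i$ if and only if it lies in $\bigcup A_i$ or is interior to a line with both endpoints in $\bigvee A_i$.*

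**(B)** *Every maximal chain of $\mathcal B$ is the set of initial sections of a reflection order. In particular, every biclosed set is an initial section of a reflection order.*

**(C)** *$\mathcal B$ is an inverse limit of finite lattices. It is algebraic and completely semidistributive.*

**(D)** *The braid graph of every finite set $R\subseteq\Phi^+$ is connected.*

We obtain joins from the lattice of torsion classes of a preprojective algebra. In Dynkin type this lattice is the weak order, by Mizuno [Mi]. Dana, Speyer and Thomas [DST, Remark 6.10] suggested attaching a biclosed set to a torsion class in general, by taking dimension vectors of bricks. We prove that this works, by deforming the preprojective algebra (Sections 4 and 5). An induction over Bruhat ideals of reflections then shows that every biclosed set arises and that joins are preserved (Section 6). Unfolding (Section 3) allows arbitrary Coxeter matrices. The remaining assertions are deduced combinatorially (Section 7).

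Besides standard facts on root systems and torsion pairs, the only external input is one theorem of Crawley-Boevey, stated in Section 4.

## 2. Lines and Bruhat ideals

Let $V$ have basis $(\alpha_s)_{s\in S}$, with $(\alpha_r,\alpha_s)=-2\cos(\pi/m_{rs})$. The reflection in a root $\gamma$ is $t_\gamma v=v-(v,\gamma)\gamma$. Put $|\gamma|=\ell(t_\gamma)$.

By [D1, D2], a line $L$ is the positive system of a maximal dihedral reflection subgroup $W_L=\langle t_\mu,t_\nu\rangle$. The simple roots $\mu,\nu$ of $W_L$ are the endpoints of $L$, and $(\mu,\nu)\le0$. In their linear order, the roots of $L$ are
$$\mu,\ t_\mu\nu,\ t_\mu t_\nu\mu,\ \dots,\ t_\nu t_\mu\nu,\ t_\nu\mu,\ \nu .$$
A set is biclosed exactly when it meets each line in an initial or final segment. A simple root is an endpoint of every line containing it. If $\alpha_s\notin L$, then $sL$ is a line with endpoints $s\mu,s\nu$.

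For $A\subseteq\Phi^+$ put $H_A=A\cup-(\Phi^+\setminus A)$, and define $w\cdot A$ by $H_{w\cdot A}=wH_A$. This action preserves $\mathcal B$ [D3, Lemma 4.1]. Explicitly,
$$\alpha_s\in s\cdot A\iff\alpha_s\notin A,\qquad s\beta\in s\cdot A\iff\beta\in A\quad(\beta\in\Phi^+\setminus\{\alpha_s\}).$$
Thus $s$ exchanges the intervals $[\emptyset,\Phi^+\setminus\{\alpha_s\}]$ and $[\{\alpha_s\},\Phi^+]$ of $\mathcal B$ by order isomorphisms.

If $\gamma\in\Phi^+$ is not simple, some $s$ has $(\gamma,\alpha_s)>0$. We say that such an $s$ *lowers* $\gamma$. Then $s\gamma\in\Phi^+$ and $|s\gamma|=|\gamma|-2$, and $\gamma$ is a positive combination of $s\gamma$ and $\alpha_s$. Define the finite set
$$I_\gamma=\{\beta\in\Phi^+ : t_\beta\le t_\gamma\text{ in Bruhat order}\}.$$

**Lemma 2.1.**

1. *If $s$ lowers $\gamma$, then $\alpha_s,s\gamma\in I_\gamma$, and $s$ permutes $I_\gamma\setminus\{\alpha_s\}$.*
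2. *If $\gamma$ is interior to a line $L$, then the endpoints $\mu,\nu$ of $L$ lie in $I_\gamma$. In particular $|\mu|,|\nu|<|\gamma|$.*

*Proof.* (1) The generator $s$ is both a left and a right descent of $t_\gamma$. By the lifting property [BB, Proposition 2.2.7], the Bruhat interval $[e,t_\gamma]$ is stable under left and right multiplication by $s$.

(2) Induct on $|\gamma|$, and let $s$ lower $\gamma$. If $\alpha_s\notin L$, then $s\mu,s\nu\in I_{s\gamma}\subseteq I_\gamma$, and (1) applies. Otherwise, say $\alpha_s=\mu$. Then $s\gamma$ equals $\nu$ or is interior to $L$, so $\nu\in I_{s\gamma}$. ∎

**Lemma 2.2.** *Let $\mathcal X$ be a $W$-stable family of subsets of $\Phi^+$. Suppose that for every $X\in\mathcal X$ and every line $L$:*

* *if both endpoints of $L$ lie in $X$, then $L\subseteq X$;*
* *if neither does, then $L\cap X=\emptyset$.*

*Then every member of $\mathcal X$ is biclosed.*

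*Proof.* List the roots of $L$ from one end as $\rho_1=\mu,\rho_2,\dots$. For $1\le k<\#L$, let $w=t_\mu t_\nu\cdots$ have $k$ factors. Then
$$w\{\mu,\nu\}=\{-\rho_k,\rho_{k+1}\},\qquad wL=\{-\rho_1,\dots,-\rho_k\}\cup\bigl(L\setminus\{\rho_1,\dots,\rho_k\}\bigr).$$
Suppose $X$ contains exactly one of $\rho_k,\rho_{k+1}$. Then $w^{-1}\cdot X$ contains both or neither of $\mu,\nu$. Hence $X\cap L$ is $\{\rho_1,\dots,\rho_k\}$ or its complement in $L$. The same argument applies from the other end.

If $X$ separates no two consecutive roots, then $X\cap L$ is empty, all of $L$, or one of the two halves of an infinite line. In every case it is an initial or final segment. ∎

Until the last paragraph of Section 6, we assume that $S$ is finite.

## 3. Unfolding

The following construction generalizes Lusztig's embedding of $H_4$ in $E_8$; compare [HP]. Let $\mathsf M$ be the set of finite labels $m_{rs}$ with $r\ne s$. Put
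$$\Omega=\prod_{m\in\mathsf M}\{1,\dots,m-1\},\qquad c_k=\prod_{m\in\mathsf M}\sin(\pi k_m/m)>0\quad(k\in\Omega).$$
Define a graph on $Q=S\times\Omega$ with the following edges, for $r\ne s$.

* If $m=m_{rs}<\infty$, join $(r,l)$ and $(s,k)$ by one edge when $|k_m-l_m|=1$ and all other coordinates of $k$ and $l$ agree.
* If $m_{rs}=\infty$, join $(r,k)$ and $(s,k)$ by two edges.

Give $\mathbb R^Q$ the form $(e_i,e_j)=2\delta_{ij}-\#\{\text{edges between }i\text{ and }j\}$. This is the standard representation of a Coxeter group $\widetilde W$, with generators $s_j$ and roots $\widetilde\Phi\subseteq\mathbb Z^Q$. Call $J\subseteq Q$ *independent* if it spans no edge, and then put $s_J=\prod_{j\in J}s_j$. Each $J_s=\{s\}\times\Omega$ is independent. Write $\tilde s=s_{J_s}$.

Define $p:\mathbb R^Q\to V$ by $p(e_{(s,k)})=c_k\alpha_s$. The identity $\sin((k-1)\theta)+\sin((k+1)\theta)=2\cos\theta\sin(k\theta)$ gives
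$$\sum_k (e_{(r,l)},e_{(s,k)})\,c_k=c_l\,(\alpha_r,\alpha_s).$$
Hence $p\tilde s=sp$. So each $w\in W$ has a *lift*, meaning some $\tilde w\in\widetilde W$ with $p\tilde w=wp$.

The *packet* of $\gamma\in\Phi^+$ is
$$P(\gamma)=\{\rho\in\widetilde\Phi^+:p(\rho)\in\mathbb R_{>0}\gamma\}.$$
We have $P(\alpha_s)=\{e_j:j\in J_s\}$. Also $\tilde wP(\gamma)=P(w\gamma)$ for any lift $\tilde w$, whenever $w\gamma\in\Phi^+$. Thus each packet is a nonempty finite set of pairwise orthogonal roots, and $\prod_{\rho\in P(\gamma)}t_\rho$ is a lift of $t_\gamma$.

**Lemma 3.1.** *Let $L\subseteq\Phi^+$ be a line with endpoints $\mu,\nu$. If a closed set $X\subseteq\widetilde\Phi^+$ contains $\Delta=P(\mu)\cup P(\nu)$, then it contains $P(\gamma)$ for every $\gamma\in L$.*

*Proof.* Suppose that $\rho\in P(\mu)$ and $\rho'\in P(\nu)$ satisfy $(\rho,\rho')>0$. Then $v=p(t_\rho\rho')=a\nu-b\mu$ with $a,b>0$. Let $V_+$ be the cone spanned by the simple roots. Every $wv$ is the image of a root under $p$, so it lies in $V_+$ or in $-V_+$.

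Since $(\mu,\nu)\le0$, we have $t_\mu v\in V_+$ and $t_\nu v\in-V_+$. So there are $u\in W$ and $s\in S$ with $uv\in V_+$ and $suv\in-V_+$. This forces $uv\in\mathbb R\alpha_s$, so $v$ is a multiple of a root. That is impossible, because every root in the plane of $L$ lies in $\pm L$.

Hence the Gram matrix of $\Delta$ is a symmetric generalized Cartan matrix. Let $G=\langle t_\rho:\rho\in\Delta\rangle$. The real root system of that Cartan matrix maps onto $G\Delta$, preserving signs. Therefore each positive root in $G\Delta$ is obtained from an element of $\Delta$ by a sequence of reflections $t_\rho$ with $\rho\in\Delta$, each adding a positive multiple of $\rho$. All these roots lie in $X$, since $X$ is closed.

Finally, $G$ contains lifts of $t_\mu$ and $t_\nu$, so $P(\gamma)\subseteq G\Delta$ for all $\gamma\in L$. ∎

## 4. Homomorphisms between bricks

Replace each edge of the graph by two opposite arrows $a,a^*$, and choose signs $\epsilon(a)=-\epsilon(a^*)\in\{\pm1\}$. For $\lambda\in\mathbb C^Q$, a *$\lambda$-module* is a finite-dimensional complex representation $M$ of this quiver satisfying
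$$\sum_{a\text{ into }j}\epsilon(a)M_aM_{a^*}=\lambda_j\,\mathrm{id}_{M_j}\qquad(j\in Q).$$
These are the modules over the deformed preprojective algebra of [CBH]. Taking traces gives $\lambda\cdot\dim M=0$, where $\dim M\in\mathbb Z^Q$. A *brick* is a $\lambda$-module with endomorphism ring $\mathbb C$. We write $\hom=\dim\operatorname{Hom}$.

Crawley-Boevey proved that the dimension vector of a simple $\lambda$-module is a positive real or imaginary root [CB2, Theorem 1.2]. Imaginary roots have nonpositive norm, so this gives:

**(CB)** *If $Z$ is a simple $\lambda$-module and $(\dim Z,\dim Z)>0$, then $\dim Z\in\widetilde\Phi^+$.*

For $\lambda$-modules $M,N$, consider the standard complex $C(M,N)$ (compare [CB1]):
$$\bigoplus_j\operatorname{Hom}_{\mathbb C}(M_j,N_j)\xrightarrow{d^0}\bigoplus_{a:i\to j}\operatorname{Hom}_{\mathbb C}(M_i,N_j)\xrightarrow{d^1}\bigoplus_j\operatorname{Hom}_{\mathbb C}(M_j,N_j),$$
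$$(d^0f)_a=N_af_i-f_jM_a,\qquad (d^1g)_j=\sum_{a\text{ into }j}\epsilon(a)(N_ag_{a^*}+g_aM_{a^*}).$$
Clearly $H^0=\operatorname{Hom}(M,N)$. For linear maps $h_j:N_j\to M_j$ we have
$$\sum_j\operatorname{tr}\bigl(h_j(d^1g)_j\bigr)=\sum_{a:i\to j}\epsilon(a)\operatorname{tr}\bigl((h_jN_a-M_ah_i)g_{a^*}\bigr),$$
so $H^2\cong\operatorname{Hom}(N,M)^*$. The Euler characteristic gives
$$\hom(M,N)+\hom(N,M)=(\dim M,\dim N)+\dim H^1C(M,N).\tag{1}$$
Call $M$ *rigid* if $H^1C(M,M)=0$. By (1), a brick with dimension vector in $\widetilde\Phi^+$ is rigid.

**Lemma 4.1.** *Every composition factor of a rigid $\lambda$-module $M$ has dimension vector in $\widetilde\Phi^+$.*

*Proof.* We use an argument of Mukai [Mu]. Let $Z\subseteq M$ be simple. Let $N$ be the largest submodule of $M$ all of whose composition factors are isomorphic to $Z$, and put $N'=M/N$. Then $\operatorname{Hom}(N,N')=0$.

Let $C'\subseteq C(M,M)$ be the subcomplex of maps that preserve $N$. There are exact sequences
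$$0\to C'\to C(M,M)\to C(N,N')\to0,$$
$$0\to C(N',N)\to C'\to C(N,N)\oplus C(N',N')\to0.$$
Since $H^0C(N,N')=0$, the first gives $H^1C'=0$. Since $H^2C(N',N)=0$, the second then shows that $N$ and $N'$ are rigid.

By (1), $(\dim N,\dim N)=2\hom(N,N)>0$. As $\dim N$ is a multiple of $\dim Z$, (CB) applies to $Z$. Induction on dimension, applied to $N'$, finishes the proof. ∎

**Lemma 4.2.** *Let $X_1,\dots,X_n$ be $0$-modules that are bricks, and let $U\subseteq\mathbb R^Q$ be the span of their dimension vectors. Then there are $\lambda$ and $\lambda$-modules $X_1',\dots,X_n'$ such that:*

* *$\dim X_k'=\dim X_k$ and $\hom(X_k',X_l')\le\hom(X_k,X_l)$ for all $k,l$;*
* *every $\lambda$-module has its dimension vector in $U$.*

*Proof.* Fix the vector spaces of $X_k$. On the space of all quiver representations on these vector spaces, consider the map
$$M\longmapsto\Bigl(\sum_{a\text{ into }j}\epsilon(a)M_aM_{a^*}\Bigr)_{j\in Q}.$$
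It takes values in the hyperplane of tuples of total trace zero. Its differential at $X_k$ is the map $d^1$ of $C(X_k,X_k)$, whose cokernel has dimension $\hom(X_k,X_k)=1$. So it is a submersion to that hyperplane at $X_k$.

Consequently, any given neighbourhood of $X_k$ contains a $\lambda$-module for every sufficiently small $\lambda$ annihilating $U$. Since $\hom=\dim\ker d^0$ is upper semicontinuous, small neighbourhoods give the required inequalities.

Each $d\in\mathbb Z^Q\setminus U$ cuts out a proper subspace $\lambda\cdot d=0$ of the annihilator of $U$. Choose $\lambda$ outside these countably many subspaces. ∎

From now on, "module" and "brick" refer to $\lambda=0$ unless stated otherwise.

**Proposition 4.3.**

1. *If $X,Y$ are bricks with the same dimension vector $\rho\in\widetilde\Phi^+$, then $\operatorname{Hom}(X,Y)\ne0$.*
2. *Let $L\subseteq\widetilde\Phi^+$ be a line with endpoints $\mu,\nu$. Let $X_1,X_2,Y$ be bricks with $\dim X_1=\mu$, $\dim X_2=\nu$ and $\dim Y\in L$. Then $\operatorname{Hom}(X_1\oplus X_2,Y)\neq0$ and $\operatorname{Hom}(Y,X_1\oplus X_2)\ne0$.*

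*Proof.* Apply Lemma 4.2 to the given bricks. It suffices to prove the assertions for the deformed modules. These are again bricks, hence rigid.

(1) The root $\rho$ is a primitive vector of $\mathbb Z^Q$, and all dimension vectors of $\lambda$-modules lie in $\mathbb R\rho$. So $X'$ and $Y'$ are simple. By (1) there is a nonzero map between them in some direction. Hence $X'\cong Y'$.

(2) By Lemma 4.1, all composition factors of $X_1',X_2',Y'$ have dimension vectors in $\widetilde\Phi^+\cap U=L$. An endpoint of $L$ is not a sum of two or more roots of $L$, so $X_1'$ and $X_2'$ are simple.

Let $Z$ be a composition factor of $Y'$. Its dimension vector $\rho$ is a nonnegative combination of $\mu,\nu$, and $(\rho,\rho)=2$. So $(\rho,\mu)>0$ or $(\rho,\nu)>0$. By formula (1) and simplicity, $Z$ is isomorphic to $X_1'$ or $X_2'$. Apply this to a simple submodule and to a simple quotient of $Y'$. ∎

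## 5. From torsion classes to biclosed sets

Let $\mathcal M$ be the category of modules. For a class $\mathcal Y$ of modules, put
$$\mathcal Y^\perp=\{M:\operatorname{Hom}(\mathcal Y,M)=0\},\qquad {}^\perp\mathcal Y=\{M:\operatorname{Hom}(M,\mathcal Y)=0\}.$$
A *torsion class* is a class containing $0$ and closed under quotients and extensions. Every ${}^\perp\mathcal Y$ is one. We use two standard facts.

* For a torsion class $T$, each module $M$ has a unique submodule $M_T\in T$ with $M/M_T\in T^\perp$.
* Torsion classes form a complete lattice. The join $\bigvee T_i$ consists of the modules with a finite filtration whose factors lie in $\bigcup T_i$.

For $T\subseteq T'$, call $\mathcal H(T,T')=T'\cap T^\perp$ the *layer* between them.

**Lemma 5.1.** *Let $\mathcal H=\mathcal H(T_0,T_1)$. The map $T\mapsto T\cap\mathcal H$ is an isomorphism from $[T_0,T_1]$ to the poset of classes $\mathcal H\cap{}^\perp\mathcal Y$ with $\mathcal Y\subseteq\mathcal H$. Moreover, $T^\perp\cap\mathcal H=(T\cap\mathcal H)^\perp\cap\mathcal H$.*

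*Proof.* A module $M\in T_1$ lies in $T$ if and only if $M/M_{T_0}\in T\cap\mathcal H$. So the map is an order embedding. The last formula follows too, since maps from $M$ to objects of $\mathcal H$ factor through $M/M_{T_0}$.

For $M\in\mathcal H$ we have $M/M_T\in T^\perp\cap\mathcal H$. Hence $T\cap\mathcal H=\mathcal H\cap{}^\perp(T^\perp\cap\mathcal H)$. Conversely, $\mathcal H\cap{}^\perp\mathcal Y$ is the image of $T_1\cap{}^\perp\mathcal Y$. ∎

### Reflection functors

We recall the reflection functors of [BK]. Let $J\subseteq Q$ be independent. Let $E_j$ be the simple module of dimension $e_j$. Let $\mathcal E_J$ be the torsion class of modules supported on $J$; these are the direct sums of the $E_j$ with $j\in J$. Put $\mathcal T_J={}^\perp\mathcal E_J$ and $\mathcal F_J=\mathcal E_J^\perp$. A torsion class containing no $E_j$ with $j\in J$ is contained in $\mathcal T_J$.

For $j\in J$ put $\overline M_j=\bigoplus_{a:i\to j}M_i$, and define
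$$\mathrm{in}_j=(\epsilon(a)M_a):\overline M_j\to M_j,\qquad \mathrm{out}_j=(M_{a^*}):M_j\to\overline M_j .$$
Then $M\in\mathcal T_J$ exactly when all $\mathrm{in}_j$ are surjective, and $M\in\mathcal F_J$ exactly when all $\mathrm{out}_j$ are injective. Replacing each $M_j$ by the image of $\mathrm{in}_j$ gives a submodule in $\mathcal T_J$ with quotient in $\mathcal E_J$. So $\mathcal T_J^\perp=\mathcal E_J$.

The relation at $j$ says $\mathrm{in}_j\mathrm{out}_j=0$. The relations outside $J$ involve the arrows at $j$ only through $\varphi_j=\mathrm{out}_j\mathrm{in}_j$. Hence $\mathcal T_J$ and $\mathcal F_J$ are both equivalent to the category of the following data:

* the spaces and arrows outside $J$, and endomorphisms $\varphi_j$ of $\overline M_j$, satisfying the relations outside $J$;
* subspaces $K_j$ with $\operatorname{im}\varphi_j\subseteq K_j\subseteq\ker\varphi_j$.

One takes $M_j=\overline M_j/K_j$ for $\mathcal T_J$, and $M_j=K_j$ for $\mathcal F_J$. This gives an equivalence
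$$\Sigma:\mathcal T_J\to\mathcal F_J,\qquad\dim\Sigma M=s_J\dim M .$$
The maps $\varphi_j$ induce a homomorphism $M\to\Sigma M$ that is the identity outside $J$.

We have $\mathcal T_J=\mathcal H(0,\mathcal T_J)$ and $\mathcal F_J=\mathcal H(\mathcal E_J,\mathcal M)$. By Lemma 5.1, $\Sigma$ therefore induces an order isomorphism
$$\sigma=\sigma_J:[0,\mathcal T_J]\to[\mathcal E_J,\mathcal M],\qquad \sigma T\cap\mathcal F_J=\Sigma T .$$
For $T\subseteq T'\subseteq\mathcal T_J$, the last formula of that lemma gives
$$\mathcal H(\sigma T,\sigma T')=\Sigma\,\mathcal H(T,T').\tag{2}$$

**Lemma 5.2.** *For a torsion class $T\subseteq\mathcal T_J$, put $T^+=T\vee\mathcal E_J$ and $T^-=T^+\cap\mathcal T_J$. Then $T\subseteq T^-\subseteq T^+=\sigma T^-$.*

*Proof.* We first claim that if $M\in T^+$, $Z\in\mathcal E_J$ and $f:M\to Z$, then $\ker f\in T^+$. If $M\in T$ then $f=0$, and the case $M\in\mathcal E_J$ is clear. The claim passes to extensions: for $M'\subseteq M$, the module $\ker f$ has the submodule $\ker(f|_{M'})$, with quotient $\ker(M/M'\to Z/f(M'))$. This proves the claim.

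Now let $M\in\mathcal T_J$, and let $N$ be the image of $M\to\Sigma M$. This map has kernel and cokernel in $\mathcal E_J$. Using the claim,
$$M\in T^+\iff N\in T^+\iff\Sigma M\in T^+ .$$
Thus $\Sigma T^-=T^+\cap\mathcal F_J$, that is, $\sigma T^-=T^+$. ∎

**Proposition 5.3.** *Let $\rho\in\widetilde\Phi^+$, and let $0=T_0\subseteq\dots\subseteq T_n=\mathcal M$ be torsion classes. Exactly one layer $\mathcal H(T_{i-1},T_i)$ contains a brick of dimension $\rho$.*

*Proof.* There is no nonzero map from a layer to a later layer. So uniqueness follows from Proposition 4.3(1).

For existence, induct on the height of $\rho$. The simple module $E_j$ lies in some layer, which settles the case $\rho=e_j$. Otherwise choose $j$ such that $\rho'=s_j\rho$ is a positive root of smaller height, and take $J=\{j\}$. Note that $\rho'\ne e_j$.

Each layer of a refinement of the chain lies in a layer of the original chain. Apply Lemma 5.2 to the last term not containing $E_j$, and insert $T^-\subseteq T^+$ after it. We may thus assume that $T_r\subseteq\mathcal T_J$ and $T_{r+1}=\sigma T_r$ for some $r$. Consider the two chains
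$$0\subseteq\mathcal E_J=\sigma T_0\subseteq\dots\subseteq\sigma T_r=T_{r+1}\subseteq\mathcal M,$$
$$0\subseteq T_r=\sigma^{-1}T_{r+1}\subseteq\dots\subseteq\sigma^{-1}T_n=\mathcal T_J\subseteq\mathcal M .$$

Suppose that no $\mathcal H(T_{i-1},T_i)$ contains a brick of dimension $\rho$. By (2), only the first and last layers of these two chains can contain a brick of dimension $\rho'$. The first layer of the first chain and the last layer of the second both equal $\mathcal E_J$, which contains none. By induction, both $T_{r+1}^\perp$ and $T_r$ therefore contain bricks of dimension $\rho'$. Since $T_r\subseteq T_{r+1}$, this contradicts Proposition 4.3(1). ∎

Define
$$\widetilde B(T)=\{\rho\in\widetilde\Phi^+:T\text{ contains a brick of dimension }\rho\}.$$
For $T\subseteq T'$, Proposition 5.3 shows that $\widetilde B(T')\setminus\widetilde B(T)$ consists of the roots that are dimension vectors of bricks in $\mathcal H(T,T')$. So (2) gives
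$$\widetilde B(\sigma_JT)=s_J\widetilde B(T)\sqcup\{e_j:j\in J\}\qquad(T\subseteq\mathcal T_J).\tag{3}$$

**Corollary 5.4.** *For every torsion class $T$, the set $\widetilde B(T)$ is biclosed in $\widetilde\Phi^+$.*

*Proof.* For $J=\{j\}$, every torsion class lies in the domain or the range of $\sigma_J$. By (3), the family of all sets $\widetilde B(T)$ is therefore $\widetilde W$-stable. The positive roots outside $\widetilde B(T)$ are dimension vectors of bricks in $T^\perp$. So Proposition 4.3(2) gives both hypotheses of Lemma 2.2. ∎

## 6. Existence of joins

We return to $W$, and write $\mathcal E_s,\mathcal T_s,\sigma_s$ when $J=J_s$. A torsion class $T$ is *pure at* $\gamma\in\Phi^+$ if $P(\gamma)$ is contained in $\widetilde B(T)$ or disjoint from it. It is *pure* if it is pure at every $\gamma$. Put
$$B(T)=\{\gamma\in\Phi^+:P(\gamma)\subseteq\widetilde B(T)\}.$$
For example, $\mathcal E_s$ is pure and $B(\mathcal E_s)=\{\alpha_s\}$.

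If $T$ is pure at $\alpha_s$, then either $T\subseteq\mathcal T_s$ or $T\supseteq\mathcal E_s$. Call $T$ *$s$-lower* or *$s$-upper* accordingly, and let $s\cdot T$ be $\sigma_sT$ or $\sigma_s^{-1}T$. Formula (3) has two consequences.

**(P1)** We have $B(s\cdot T)=s\cdot B(T)$, and $s\cdot T$ is pure at $\alpha_s$. For $\beta\ne\alpha_s$, the class $s\cdot T$ is pure at $s\beta$ if and only if $T$ is pure at $\beta$.

**(P2)** If $T$ is $s$-lower, then $\widetilde B(T\vee\mathcal E_s)\setminus P(\alpha_s)$ is stable under $\tilde s$.

For (P2), note that by Lemma 5.2, $\tilde s$ maps this set onto $\widetilde B(T^-)\subseteq\widetilde B(T^+)\setminus P(\alpha_s)$.

**Lemma 6.1.** *If $T$ is pure, then $B(T)$ is biclosed.*

*Proof.* These sets form a $W$-stable family by (P1). By Corollary 5.4, Lemma 3.1 applies to $\widetilde B(T)$ and to its complement. This gives the hypotheses of Lemma 2.2. ∎

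The next proposition compares joins of torsion classes with an arbitrary biclosed set.

**Proposition 6.2.** *Let $\gamma\in\Phi^+$. Let $(T_i)$ be a nonempty family of torsion classes, each pure at every root of $I_\gamma$, and let $T=\bigvee T_i$.*

* **(a)** *$T$ is pure at $\gamma$.*
* **(b)** *Suppose that $A\in\mathcal B$ and $B(T_i)\cap I_\gamma\subseteq A$ for all $i$. If $\gamma\in B(T)$, then $\gamma\in A$.*

*Proof.* We induct on $|\gamma|$, for all families and all $A$ simultaneously.

Let $\gamma=\alpha_s$. If every $T_i$ is $s$-lower, so is $T$. Otherwise some $T_i$ is $s$-upper. Then so is $T$, and the hypothesis of (b) gives $\alpha_s\in A$.

Now let $\gamma$ be nonsimple, and let $s$ lower $\gamma$. Since $\alpha_s\in I_\gamma$, each $T_i$ is $s$-lower or $s$-upper.

*Step 1. Suppose the $T_i$ are all $s$-lower or all $s$-upper. Then (a) holds. So does (b), provided that $\alpha_s\notin A$ in the first case and $\alpha_s\in A$ in the second.*

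Since $\sigma_s$ is an isomorphism of intervals, $s\cdot T=\bigvee s\cdot T_i$. By Lemma 2.1(1) and (P1), each $s\cdot T_i$ is pure on $I_\gamma$, which contains $I_{s\gamma}$. In the setting of (b) we also have $B(s\cdot T_i)\cap I_\gamma\subseteq s\cdot A$. Apply the induction hypothesis to $s\gamma$, the family $(s\cdot T_i)$ and the set $s\cdot A$. Then use (P1) to return to $\gamma$.

*Step 2. Put $T_i'=T_i\vee\mathcal E_s$. Then $T_i'$ is pure on $I_\gamma$. If $A$ is as in (b) and $\alpha_s\in A$, then $B(T_i')\cap I_\gamma\subseteq A$.*

If $T_i$ is $s$-upper, then $T_i'=T_i$. So let $T_i$ be $s$-lower. At a root $\beta\in I_\gamma\setminus\{\gamma\}$, both assertions follow from the induction hypothesis for $\beta$ and the family $\{T_i,\mathcal E_s\}$. In particular they hold at $s\gamma$.

By (P2), $T_i'$ is then pure at $\gamma$. If $\gamma\in B(T_i')$, then (P2) gives $s\gamma\in B(T_i')$, so $s\gamma\in A$. Since $\alpha_s\in A$ and $A$ is closed, $\gamma\in A$.

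*Step 3. Conclusion.* If all $T_i$ are $s$-lower, (a) follows from Step 1. Otherwise $T=\bigvee T_i'$, and (a) follows from Step 1 for the family $(T_i')$.

If $\alpha_s\notin A$, then all $T_i$ are $s$-lower, and (b) follows from Step 1. If $\alpha_s\in A$, apply Step 1 to $(T_i')$ and use $T\subseteq\bigvee T_i'$. ∎

**Proposition 6.3.** *$\mathcal B$ is a complete lattice. Moreover:*

**(†)** *if $A\in\mathcal B$ and $\alpha_s\notin A$, then $(A\vee\{\alpha_s\})\setminus\{\alpha_s\}$ is biclosed.*

*Proof.* For $A\in\mathcal B$, let $T_A$ be the join of all pure $T$ with $B(T)\subseteq A$. By Proposition 6.2, $T_A$ is pure and $B(T_A)\subseteq A$.

We show that $\gamma\in A$ implies $\gamma\in B(T_A)$, by induction on $|\gamma|$ for all $A$. If $\gamma=\alpha_s$, then $\mathcal E_s\subseteq T_A$. Otherwise let $s$ lower $\gamma$, and put $A'=s\cdot A$. By induction, the subset $B(T_{A'})$ of $A'$ contains $s\gamma$ and agrees with $A'$ at $\alpha_s$. Hence $\gamma\in B(s\cdot T_{A'})\subseteq A$. Since $s\cdot T_{A'}$ is pure, it lies in $T_A$. This proves $B(T_A)=A$.

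For pure classes $T_i$, the set $B(\bigvee T_i)$ is biclosed by Proposition 6.2(a) and Lemma 6.1. It contains every $B(T_i)$. By Proposition 6.2(b), it lies in every biclosed set containing all the $B(T_i)$. So it is their join. Every biclosed set has the form $B(T)$ with $T$ pure, so $\mathcal B$ is a complete lattice.

If $\alpha_s\notin A$, then $C=A\vee\{\alpha_s\}$ equals $B(T_A\vee\mathcal E_s)$. By (P2), $C\setminus\{\alpha_s\}=s\cdot C$, which is biclosed. ∎

**Infinite rank.** Proposition 6.3 holds for arbitrary $S$. For finite $F\subseteq S$, let $\Phi_F^+$ be the set of positive roots supported on $F$. Given biclosed sets $A_i$, let $C_F$ be the join of the sets $A_i\cap\Phi_F^+$ in $\Phi_F^+$. A line not contained in $\Phi_F^+$ meets it in at most one root, which is an endpoint. So $C_F\cup(\Phi^+\setminus\Phi_F^+)$ is biclosed, and it contains every $A_i$. It follows that $C_{F'}\cap\Phi_F^+=C_F$ for $F\subseteq F'$. Hence $\bigcup_FC_F$ is biclosed and is the join of the $A_i$. Property (†) can then be checked in each $\Phi_F^+$.

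## 7. Proof of the Theorem

Now $S$ is arbitrary. We use only Section 2 and Proposition 6.3. Complementation makes $\mathcal B$ an ortholattice.

### Proof of (B)

We first show that if $C$ covers $A$ in $\mathcal B$, then $C\setminus A$ is a single root. Choose $\gamma\in C\setminus A$ with $|\gamma|$ minimal, and induct on this minimum.

If $\gamma=\alpha_s$, then $C=A\vee\{\alpha_s\}$, and (†) gives $A=C\setminus\{\alpha_s\}$. Otherwise let $s$ lower $\gamma$. Then $A$ and $C$ agree at $\alpha_s$. So $s\cdot C$ covers $s\cdot A$, with difference $s(C\setminus A)$, and induction applies.

Let $\mathcal C$ be a maximal chain. Unions and intersections of subchains are biclosed, so they belong to $\mathcal C$. For $\gamma\in\Phi^+$, let $C_\gamma$ be the smallest member containing $\gamma$. It covers the largest member not containing $\gamma$, which is therefore $C_\gamma\setminus\{\gamma\}$.

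It follows that the sets $C_\gamma$ are distinct, and their inclusions define a total order on $\Phi^+$. The initial sections of this order are exactly the members of $\mathcal C$. Since they are all biclosed, it is a reflection order. ∎

Call $\gamma$ an *upper wall* of $D\in\mathcal B$ if $\gamma\notin D$ and $D\cup\{\gamma\}\in\mathcal B$. We record two facts.

**(W1)** If $A\subseteq C$ in $\mathcal B$ and $\gamma\in C\setminus A$, then some $D\in[A,C]$ has upper wall $\gamma$. This follows from (B) for a maximal chain through $A$ and $C$.

**(W2)** If $\gamma$ is an upper wall of $D$ and $L$ is a line through $\gamma$, then $D\cap L$ consists of all roots of $L$ strictly on one side of $\gamma$. This holds because both $D\cap L$ and $(D\cap L)\cup\{\gamma\}$ are initial or final segments. The side may be empty if $\gamma$ is an endpoint.

### Proof of (A)

The following lemma is an analogue of a property of Reading's shards [Re].

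**Lemma 7.1.** *Let $(D_i)$ be biclosed sets with upper wall $\gamma$. Suppose they all have the same intersection with each line to which $\gamma$ is interior. Then $\gamma\notin\bigvee D_i$.*

*Proof.* Induct on $|\gamma|$. If $\gamma$ is simple, then $\Phi^+\setminus\{\gamma\}$ is a biclosed upper bound.

Otherwise let $s$ lower $\gamma$. Then $\gamma$ is interior to the line $L_0$ through $\alpha_s$ and $\gamma$, so the $D_i$ agree at $\alpha_s$. Thus $s\cdot\bigvee D_i=\bigvee s\cdot D_i$. The sets $s\cdot D_i$ have upper wall $s\gamma$.

Suppose $s\gamma$ is interior to a line $L$. Then either $L=L_0$, or $\alpha_s\notin L$ and $\gamma$ is interior to $sL$. In both cases the sets $s\cdot D_i$ agree on $L$. By induction, $s\gamma\notin\bigvee s\cdot D_i$. ∎

Let $C=\bigvee A_i$ and $\gamma\in C\setminus\bigcup A_i$. By (W1), choose $D_i\in[A_i,C]$ with upper wall $\gamma$. Their join is $C$, which contains $\gamma$. By Lemma 7.1 and (W2), there is a line with $\gamma$ in its interior on which two of the $D_i$ occupy opposite sides of $\gamma$. Both endpoints of this line lie in $C$.

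The converse holds because $C$ is closed. By Lemma 2.1(2) and induction on $|\gamma|$, the set $C$ is therefore the closure of $\bigcup A_i$. ∎

### Proof of (C)

Let $I$ range over the finite unions of sets $I_\gamma$. Every finite set of roots lies in some $I$. By (A), Lemma 2.1(2) and induction on $|\gamma|$, the set $I\cap\bigvee A_i$ depends only on the sets $A_i\cap I$. By complementation the same holds for meets. Hence
$$\mathcal B_I=\{A\cap I:A\in\mathcal B\}$$
is a finite lattice under inclusion, and restriction $\mathcal B\to\mathcal B_I$ preserves all joins and meets. Biclosedness is tested on triples of roots, so $\mathcal B=\varprojlim\mathcal B_I$.

*Algebraicity.* Let $A_I$ be the smallest biclosed set with restriction $A\cap I$. Then $A_I\subseteq C$ if and only if $A\cap I\subseteq C$, for $C\in\mathcal B$. A directed union of biclosed sets is biclosed, so every join is the union of its finite subjoins. Since $A\cap I$ is finite, $A_I$ is compact. As $A=\bigvee_IA_I$, the lattice is algebraic.

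For $x\in\mathcal B_I$, let $\hat x$ be the largest biclosed set with restriction $x$. The map $x\mapsto\hat x$ is order preserving.

**Lemma 7.2.** *If $y$ covers $x$ in $\mathcal B_I$, then $y=x\cup\{\gamma\}$ for an upper wall $\gamma$ of $\hat x$.*

*Proof.* Pick $\gamma\in y\setminus x$. By (W1), some $D\in[\hat x,\hat y]$ has upper wall $\gamma$. Then $x\subseteq D\cap I\subsetneq y$, so $D=\hat x$. Thus $x\cup\{\gamma\}$ lies in $\mathcal B_I$, and it equals $y$. ∎

*Semidistributivity.* Suppose that $A\wedge C_i=D$ for all $i$ in a nonempty index set, but $A\wedge\bigvee C_i\ne D$. Choose $I$ on which these two sets differ, and denote restrictions by lower-case letters. Choose a cover $d\cup\{\gamma\}$ of $d$ below $a\wedge\bigvee c_i$. Since $a\wedge c_i=d$, we have $\gamma\notin c_i$.

By (W1), enlarge each $\hat c_i$ to a biclosed set $D_i$ with upper wall $\gamma$. Each $D_i$ contains $\hat d$, which also has upper wall $\gamma$. By (W2), each $D_i$ agrees with $\hat d$ on every line to which $\gamma$ is interior. Lemma 7.1 gives $\gamma\notin\bigvee D_i$. But $\bigvee D_i\supseteq\bigvee C_i\ni\gamma$, a contradiction. The dual law follows by complementation. ∎

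### Proof of (D)

**Lemma 7.3.** *Let $\beta\ne\gamma$ be upper walls of $A\in\mathcal B$, and let $L$ be the line through them. Then $A\cap L=\emptyset$, and $A\cup L$ is biclosed.*

*Proof.* By (W2), $A\cap L$ is both a side of $\beta$ and a side of $\gamma$. So it is empty, and $\beta,\gamma$ are the endpoints of $L$.

Consider a plane spanned by $\beta$ and another root. By (W2), the elements of $H_A\setminus\{\pm\beta\}$ in this plane are the roots in an open half-plane bounded by $\mathbb R\beta$. Hence $H_A\setminus\{\pm\beta\}$ is stable under $t_\beta$. The same holds for $\gamma$. So $H_A\setminus\pm L$ is stable under $W_L$.

For each $\rho\in L$, the biclosed set $t_\rho\cdot A$ therefore contains $\rho$ and agrees with $A$ outside $L$. Any other line meets $L$ in at most one root. On such a line, $A\cup L$ thus agrees with $A$ or with some $t_\rho\cdot A$. So $A\cup L$ is biclosed. ∎

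Choose $I\supseteq R$ as above. By Lemma 7.2, a maximal chain of $\mathcal B_I$ adds one root at a time, so it defines a total order on $I$. These orders are exactly the restrictions of reflection orders. Indeed, a maximal chain lifts to $\mathcal B$ by $x\mapsto\hat x$, and the lift extends to a maximal chain, to which (B) applies. The converse is clear.

Call the reversal of a consecutive block $L\cap I$ a *move*. We show that any two maximal chains of $[x,I]$ are connected by moves, by downward induction on the size of $x$. This is the usual argument for polygonal lattices [Re].

If the chains begin by adding the same root, induction applies. Otherwise they begin by adding $\beta\ne\gamma$. Let $L$ be the line through these roots. By Lemmas 7.2 and 7.3, $x\cap L=\emptyset$ and $z=x\cup(L\cap I)$ lies in $\mathcal B_I$.

Choose maximal chains of $[x,z]$ beginning with $\beta$ and with $\gamma$. Continue both by the same maximal chain of $[z,I]$. Reflection orders are monotone on $L$, so these two chains list $L\cap I$ in opposite orders. They therefore differ by one move. By induction, each is connected to the given chain with the same first root.

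Take $x=\emptyset$ and restrict the orders to $R$. Each move either leaves the order on $R$ unchanged or reverses a consecutive block $L\cap R$. So the braid graph of $R$ is connected. This completes the proof of the Theorem. ∎
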